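\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title[Universality for the Navier--Stokes equations]{Strange attractors and universality for the Navier--Stokes equations under slip boundary conditions}
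\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional Navier--Stokes equations with a time-independent force under the perfect slip boundary conditions. We prove that every smooth flow on a closed manifold occurs, up to an arbitrarily small $C^r$ perturbation and a constant change of time, on an exponentially attracting invariant manifold of these equations, for a suitable smooth bounded domain and a suitable force. In particular, every hyperbolic strange attractor occurs as an attractor of the Navier--Stokes equations. We also construct a curved thin domain, a convex domain, and a convex closed surface in which every Leray--Hopf solution is attracted to a three-dimensional manifold whose flow is arbitrarily close to the Lorenz system with the classical parameters. The force and the velocity can be arbitrarily small. The mechanism is the failure of the uniform Korn inequality on nearly symmetric domains.
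\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem and main results}
Let $\Omega$ be a smooth bounded domain in $\R^3$ with unit outward normal $\mathbf n$, and let $f$ be a vector field on $\Omega$ that does not depend on time. For a fixed viscosity $\nu>0$ we consider
\begin{equation}\label{E:NS}
\left\{\begin{aligned}
\partial_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla\varpi=f,\quad \dv u&=0 &&\text{in }\Omega\times(0,\infty),\\
u\cdot\mathbf n=0,\quad [D(u)\mathbf n]_{\tan}&=0 &&\text{on }\partial\Omega\times(0,\infty),
\end{aligned}\right.
\end{equation}
where $D(u)=\{\nabla u+(\nabla u)^T\}/2$. Viscosity acts in \eqref{E:NS} only through the norm of $D(u)$, so the long-time behavior depends on the constant in Korn's inequality.

For a curved thin domain around a closed surface, Miura \cite{Mi1} proved estimates for the Stokes operator that are uniform in the thickness $\ep$. They rest on a uniform Korn inequality, and hence on a hypothesis about the Killing fields of the limit surface \cite[Assumption 2.3]{Mi1}. He also exhibited thin shells around the unit sphere for which the Korn constant blows up as $\ep\to0$. We determine what the fluid does in such a degenerate situation. The answer bears on a question that goes back to Lorenz \cite{Lo} and to Ruelle and Takens \cite{RT}: do the Navier--Stokes equations themselves, as opposed to truncations of them, have strange attractors, and which dynamical systems can they contain?

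Our first result says that they can contain all finite-dimensional dynamics. Let $F$ be a smooth vector field on a closed manifold $\cM$ of any dimension. We construct $\Omega$ and $f$ such that \eqref{E:NS} has an exponentially attracting invariant manifold diffeomorphic to $\cM$, on which the flow is generated by a constant multiple of a vector field as close to $F$ in $C^r$ as we wish (Theorem \ref{T:Univ}). Thus every structurally stable flow, for instance every Anosov flow, is realized up to orbit equivalence.

Our second result concerns the curved thin domain
\begin{equation}\label{E:Shell}
\Omega_\ep=\{(1+\ep h(y)+\ep z)y \mid y\in S^2,\ 0<z<1\}
\end{equation}
with the force $f(x)=\ep^3b_0\times x$. For a suitable polynomial $h$, a suitable $b_0\in\R^3$, and all small $\ep$, every Leray--Hopf solution becomes regular and is attracted exponentially to a three-dimensional invariant manifold. In the time $\tau=\ep^2t$, the equations on this manifold converge in $C^r$ to
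\begin{equation}\label{E:Lorenz}
x_1'=10(x_2-x_1),\qquad x_2'=28x_1-x_2-x_1x_3,\qquad x_3'=x_1x_2-\tfrac83x_3 .
\end{equation}
Hence \eqref{E:NS} has a Lorenz attractor. The same holds in a convex domain close to a ball, and for the two-dimensional Navier--Stokes equations on a convex surface close to a sphere (Theorem \ref{T:Top} and Corollary \ref{C:Lorenz}).

\subsection{Ideas of the proofs}
The rigid rotations $K_a(x)=a\times x$ of a ball dissipate no energy. If the boundary is moved by $\ep h$, they turn into three eigenfields of the Stokes operator with eigenvalues of order $\ep^2$, while the other eigenvalues stay away from zero. The convection term tested against a field $w$ is $-\int u\otimes u:D(w)$, and $D(w)$ is of order $\ep$ for these slow modes. For velocities of order $\ep$, dissipation and convection therefore balance on the slow modes, although the Reynolds number tends to zero. The spectral gap gives an inertial manifold, and the limit equation on it is the forced and damped Euler top
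\begin{equation}\label{E:Top}
p'=-Lp+Mp\times p+b,\qquad p\in\R^3 .
\end{equation}
The spherical harmonics of $h$ of degree two determine the symmetric matrix $M$. Harmonics of high degree produce any positive definite matrix $L$. The system \eqref{E:Lorenz} is a special case of \eqref{E:Top}.

To reach higher dimensions we join many such cavities through apertures of radius of order $\ep^2$. An aperture couples the two adjacent tops linearly and symmetrically, like a pair of gears. The symmetry of the coupling can be overcome. An axially symmetric top responds to the spin about its axis by a nonlinear change of its transverse spin, and a neighbor placed on the axis feels this change without acting back on the axial spin. The tops thus behave as one-way gates, from which we assemble an analog computer for an arbitrary polynomial differential equation.

\subsection{Literature overview}
The study of global regularity and attractors in thin domains was begun by Raugel and Sell \cite{RS}. Curved thin domains with slip conditions were treated in \cite{Mi1,Mi2,Mi3}, where the surface Navier--Stokes equations were derived; see also \cite{WB}. Killing fields are the equilibria of the unforced surface equations \cite{PSW}. Their role in Korn's inequality is explained in \cite{DV,LM}. Our trial fields in \eqref{E:Shell} refine the nearly rigid fields of Lewicka and M\"uller \cite{LM}.

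Poincar\'e \cite{Po} observed that ideal flows of uniform vorticity in an ellipsoid obey Euler's equations for a top. Versions with forcing and damping, and their relation to \eqref{E:Lorenz}, are well known as low-order models \cite{Do,GT}. Formal reductions in stress-free ellipsoids are given in \cite{VC}. The reduction of reaction-diffusion systems on domains with thin channels to coupled ordinary differential equations is due to Morita and Jimbo \cite{MJ}, among others. The idea of simulating differential equations by networks of simple units is classical \cite{Sh,FN}.

Pol\'a\v cik \cite{Pol} realized arbitrary vector fields, approximately, in parabolic equations. In fluid mechanics the closest results are the following. Tao \cite{Ta} and Torres de Lizaur \cite{To} embedded finite-dimensional dynamics in the Euler equations on Riemannian manifolds of high dimension; the invariant manifolds there are not attractors. Vakulenko \cite{Va} obtained strange attractors for the Boussinesq system, using the temperature equation and its sources. Lu, Wang, and Young \cite{LWY} obtained them for parabolic equations with time-periodic forcing. Bedrossian and Punshon-Smith \cite{BP} proved chaos for stochastically forced Galerkin truncations. Periodic orbits of the Navier--Stokes equations with steady forcing were constructed with computer assistance in \cite{AK,BBLV}. The universality results \cite{CMPP,OA} concern the paths of fluid particles, whereas ours concern the evolution of the velocity field. We know of no earlier proof that the Navier--Stokes equations with a steady force can have a strange attractor.

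\subsection{Organization of this paper}
Section \ref{S:Main} contains the precise statements, and Section \ref{S:Pre} the standard tools. In Section \ref{S:Red} we reduce the equations to their slow modes. We compute these modes for nearly round regions in Section \ref{S:Round} and for domains with many cavities in Section \ref{S:Net}. Section \ref{S:ODE} shows that networks of tops are universal. The main results are proved in Section \ref{S:Pf}, and two auxiliary lemmas in Appendix \ref{S:App}.

\section{Main results}\label{S:Main}

Besides \eqref{E:NS} we consider, on a closed surface $\Gamma\subset\R^3$, the equations
\begin{equation}\label{E:SNS}
\partial_tu+\overline\nabla_uu-2\nu P\dv_\Gamma D(u)+\nabla_\Gamma\varpi=Pf,\qquad \dv_\Gamma u=0
\end{equation}
for a tangential field $u$. Here $P$ is the projection onto the tangent plane and $D(u)$ is the symmetric part of the covariant derivative. This is the limit equation of \cite{Mi3} for constant thickness and no friction.

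In both cases let $\cV$ be the space of solenoidal $H^1$ vector fields tangent to $\partial\Omega$, respectively to $\Gamma$, and let $\cH$ be its closure in $L^2$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ product and norm. The measure is Lebesgue measure or area, except that on \eqref{E:Shell} we use $\ep^{-1}dx$. Both problems have the weak form
\begin{equation}\label{E:Weak}
\frac{d}{dt}(u,w)+2\nu(D(u),D(w))=\int u\otimes u:D(w)+(f,w),\qquad w\in\cV .
\end{equation}
The Stokes operator $A$ is the self-adjoint operator on $\cH$ associated with the form $2\nu\|D(u)\|^2$. Our phase space is $\cX=D((1+A)^{3/8})$, which is contained in $L^4$. Solutions in $C([0,T];\cX)$ are unique, and they are smooth for $t>0$ if $f$ is smooth. A Leray--Hopf solution is a weak solution that satisfies the energy inequality starting from time $0$ and from almost every later time.

\begin{definition}\label{D:IM}
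Let $G$ be a $C^r$ vector field on a closed ball $\mathbb B\subset\R^N$ that points inward on $\partial\mathbb B$. A $C^r$ embedding $\iota\colon\mathbb B\to\cX$ is an \emph{inertial manifold with reduced field $G$} if the following holds for some $\gamma>0$.
\begin{itemize}
\item[(I1)] If $a'=G(a)$, then $\iota(a(t))$ solves \eqref{E:Weak}.
\item[(I2)] For every Leray--Hopf solution $u$ there are $T\ge0$ and a solution of $a'=G(a)$ on $[T,\infty)$ such that $u\in C([T,\infty);\cX)$ and $\|u(t)-\iota(a(t))\|_{\cX}=O(e^{-\gamma t})$.
\item[(I3)] If $a_0$ is an interior point of $\mathbb B$ and $u(0)$ is close enough to $\iota(a_0)$ in $\cX$, then we can take $T=0$ and $\|u(t)-\iota(a(t))\|_{\cX}\le Ce^{-\gamma t}\|u(0)-\iota(a_0)\|_{\cX}$.
\end{itemize}
A family of problems indexed by $\ep$ \emph{reduces to} a vector field $G_0$ on $\R^N$ if the following holds for every $r\ge1$ and every sufficiently large ball $\mathbb B$ centered at $0$. For small $\ep$ there is a $C^r$ inertial manifold $\iota_\ep\colon\mathbb B\to\cX$ with reduced field $\ep^2G_\ep$, such that $G_\ep\to G_0$ in $C^r(\mathbb B)$ and $\|\iota_\ep(a)\|_{L^4}\le C\ep$.
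\end{definition}

\begin{theorem}\label{T:Univ}
Let $F$ be a smooth vector field on a closed manifold $\cM$, and let $\nu>0$, $r\ge1$, and $\delta>0$. There exist a smooth bounded connected domain $\Omega\subset\R^3$ and a time-independent force $f\in C_c^\infty(\Omega)^3$ with $\|f\|_{C^r}<\delta$ for which \eqref{E:NS} has the following properties.
\begin{itemize}
\item[(a)] It has an inertial manifold, on which $\|u\|_{L^4}<\delta$.
\item[(b)] There are a $C^r$ embedding $\Psi\colon\cM\to\cX$, a constant $\lambda>0$, and a vector field $\widetilde F$ on $\cM$ with $\|\widetilde F-F\|_{C^r}<\delta$ such that $\Psi(x(\lambda t))$ is a solution whenever $x'=\widetilde F(x)$.
\item[(c)] Every solution starting in some neighborhood of $\Psi(\cM)$ in $\cX$ is global and converges exponentially to one of the solutions in \textup{(b)}.
\end{itemize}
The same properties hold for all forces sufficiently close to $f$ in $L^2(\Omega)^3$.
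\end{theorem}

\begin{corollary}\label{C:Hyp}
Every hyperbolic attractor of a smooth flow on a closed manifold is orbit equivalent to an attractor of \eqref{E:NS}, with a basin that contains a neighborhood of it in $\cX$, for some smooth bounded domain and an open set of steady forces. This applies to suspensions of the Smale--Williams solenoid and to the geodesic flow of any closed manifold of negative curvature.
\end{corollary}

A single top requires no apertures. For $h\in C^\infty(S^2)$ we consider three regions:
\begin{itemize}
\item[(R1)] the domain $\{zy\mid y\in S^2,\ 0\le z<1+\ep h(y)\}$;
\item[(R2)] the curved thin domain \eqref{E:Shell};
\item[(R3)] the surface $\{(1+\ep h(y))y\mid y\in S^2\}$, with the equations \eqref{E:SNS}.
\end{itemize}
For small $\ep$ the domain (R1) is strictly convex, and (R3) is its boundary.

\begin{theorem}\label{T:Top}
Let $\nu>0$ and $b\in\R^3$, and let $L$ and $M$ be symmetric $3\times3$ matrices with $L$ positive definite. For each of \textup{(R1)--(R3)} there are a polynomial $h$ and $b_0\in\R^3$ such that the problem with the force $\ep^3b_0\times x$ reduces to \eqref{E:Top}.
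\end{theorem}

\begin{corollary}\label{C:Lorenz}
In each of \textup{(R1)--(R3)} we can choose $h$ and $b_0$ so that the limit equation is \eqref{E:Lorenz} after an affine change of variables. For all small $\ep$ the Navier--Stokes equations then have a transitive singular-hyperbolic (Lorenz) attractor whose basin contains a neighborhood of it in $\cX$. The attractor has sensitive dependence on initial data. It supports a measure with a positive Lyapunov exponent that is the unique physical measure on it for the flow on the inertial manifold.
\end{corollary}

\begin{remark}
Our method needs slip conditions, or no boundary at all. It says nothing about no-slip walls or about turbulence at high Reynolds numbers. The domain in Theorem \ref{T:Univ} depends on $F$, $r$, and $\delta$. Corollary \ref{C:Lorenz} uses Tucker's computer-assisted theorem on \eqref{E:Lorenz}; the other results do not.
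\end{remark}

\section{Preliminaries}\label{S:Pre}

The letter $C$ denotes positive constants independent of $\ep$. We write $B$ for the unit ball, $y=x/|x|$, and $\nabla_S$ for the gradient on $S^2$.

\subsection{Vector fields}
Let $O$ be a bounded connected Lipschitz domain and $O'\subset O$ a nonempty open set. The Korn and Sobolev inequalities give
\begin{equation}\label{E:Korn}
\|u\|_{L^6(O)}+\|\nabla u\|_{L^2(O)}\le C\bigl(\|D(u)\|_{L^2(O)}+\|u\|_{L^q(O')}\bigr),\qquad q=2,6 .
\end{equation}
The constant is uniform under diffeomorphisms close to the identity, and for $q=6$ it is invariant under dilations. On a half-space, \eqref{E:Korn} holds without the last term if $u\in L^6$ and $\nabla u\in L^2$. We also use Bogovski\u\i's theorem \cite[Section III.3]{Ga}: every $g\in L^2(O)$ with mean zero is the divergence of some $v\in H_0^1(O)^3$ with $\|\nabla v\|\le C\|g\|$, and $C$ is invariant under dilations.

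For a diffeomorphism $\Theta$, the Piola transform $\Theta_*u=(D\Theta\,u/\det D\Theta)\circ\Theta^{-1}$ preserves the properties of being solenoidal and of being tangent to the boundary. It maps $\curl\alpha$ to the curl of $(D\Theta^{-T}\alpha)\circ\Theta^{-1}$. If $\alpha$ vanishes on the boundary, then $\curl\alpha$ is tangent to it. Conversely, every smooth field in $\cV(B)$ has a smooth potential $\alpha$ vanishing on $S^2$. Indeed, the tangential part of any potential is a closed form on $S^2$, so its boundary values can be removed by subtracting a gradient.

\subsection{Invariant manifolds}
Let $\phi_t$ be the flow of a $C^k$ vector field. We call a closed invariant $C^k$ submanifold \emph{$k$-attracting} if, for some $T>0$ and at each of its points, the map induced by $D\phi_T$ on the normal quotient bundle has norm less than $\min\{1,\mu^k\}$. Here $\mu$ is the least singular value of $D\phi_T$ on the tangent space.

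\begin{lemma}[\cite{Fe1,HPS}]\label{L:NH}
Let a $C^k$ vector field have a $k$-attracting manifold. Then every vector field sufficiently $C^k$-close to it near that manifold has a $k$-attracting manifold that is $C^k$-close to the given one. In particular, the induced vector fields are $C^{k-1}$-close. Every orbit starting near a $k$-attracting manifold converges exponentially to an orbit on it.
\end{lemma}

\begin{lemma}[\cite{Fe2}]\label{L:Slow}
Consider a smooth system $x'=\omega G(x,Y)$, $Y'=H(x,Y)$. Suppose that, for $x$ in a closed ball, $H(x,Y_0(x))=0$ and all eigenvalues of $\partial_YH(x,Y_0(x))$ have negative real parts. Then for each $k$ and small $\omega>0$ there is a locally invariant $C^k$ graph $Y=Y_\omega(x)$, with $Y_\omega\to Y_0$ in $C^k$ as $\omega\to0$. The linearized flow contracts transversally to the graph at an exponential rate independent of $\omega$.
\end{lemma}

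Next let $A\ge0$ be a self-adjoint operator with compact resolvent and eigenvalues $\lambda_1\le\lambda_2\le\cdots$. Let $\mathsf P$ be the spectral projection for the first $N$ eigenvalues and $\mathsf Q=1-\mathsf P$. Put $\cX=D((1+A)^{3/8})$, and let $\cV'$ be the dual of $D((1+A)^{1/2})$.

\begin{lemma}[\cite{CL,CLL,He}]\label{L:IM}
Given $r\ge1$ and $c_0>0$, there are $\theta_0,\gamma,C>0$ with the following property. Suppose that $\lambda_N\le\theta\le\theta_0$ and $\lambda_{N+1}\ge c_0$. Suppose also that $g\colon\cX\to\cV'$ is smooth, and that $g$ and its derivatives up to order $r+1$ are bounded by $\theta$. Then the graph of a map $\Phi\colon\mathsf P\cX\to\mathsf Q\cX$ with $\|\Phi\|_{C^r}\le C\theta$ is invariant for $U_t+AU=g(U)$. For every solution $U$ there is a solution $\widetilde U$ on the graph with
\[
\|U(t)-\widetilde U(t)\|_{\cX}\le Ce^{-\gamma t}\|\mathsf QU(0)-\Phi(\mathsf PU(0))\|_{\cX},\qquad t\ge0 .
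\]
\end{lemma}

This is the usual Lyapunov--Perron theorem. Its constants depend only on $r$ and $c_0$, because the proof uses $A$ only through the bounds
\[
\|e^{tA}\mathsf P\|_{\cV'\to\cX}\le Ce^{\theta t},\qquad \|e^{-tA}\mathsf Q\|_{\cV'\to\cX}\le Ct^{-7/8}e^{-c_0t/2},\qquad t>0 .
\]

\section{Reduction to the slow modes}\label{S:Red}

Consider a family of domains or surfaces of bounded total measure, with forces $\ep^3f_\ep$ satisfying $\|f_\ep\|\le C$. We add a subscript $\ep$ to $\cV$.

\begin{assumption}\label{A:Slow}
There are linear maps $E_\ep\colon\R^N\to\cV_\ep$, a number $m>0$, a positive definite matrix $L$, a homogeneous quadratic map $\mathcal B\colon\R^N\to\R^N$ with $\mathcal B(a)\cdot a=0$, and $b\in\R^N$ such that the following holds.
\begin{itemize}
\item[(H1)] $\|u\|_{L^6}\le C(\|u\|+\|D(u)\|)$ for $u\in\cV_\ep$.
\item[(H2)] $\|u\|\le C\|D(u)\|$ on a subspace of $\cV_\ep$ of codimension at most $N$.
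\item[(H3)] $\ep^{-1}(D(E_\ep a),D(u_\ep))\to0$ whenever $u_\ep\in\cV_\ep$ and $\|u_\ep\|+\|D(u_\ep)\|$ is bounded.
\item[(H4)] For $a,a'\in\R^N$,
\begin{gather*}
(E_\ep a,E_\ep a')\to m\,a\cdot a',\qquad 2\nu\ep^{-2}(D(E_\ep a),D(E_\ep a'))\to m\,La\cdot a',\\
\ep^{-1}\int E_\ep a\otimes E_\ep a:D(E_\ep a')\to m\,\mathcal B(a)\cdot a',\qquad (f_\ep,E_\ep a')\to m\,b\cdot a' .
\end{gather*}
\end{itemize}
\end{assumption}

\begin{proposition}\label{P:Red}
Under Assumption \ref{A:Slow} the family reduces to $G_0(a)=-La+\mathcal B(a)+b$.
\end{proposition}

\begin{proof}
\emph{Step 1: the spectrum.} By the min-max principle, (H2) gives $\lambda_{N+1}\ge c_0>0$ and (H4) gives $\lambda_N\le C\ep^2$. Put $q=\mathsf QE_\ep a$. The spectral subspaces are orthogonal for the form $(D(\cdot),D(\cdot))$. Hence (H3) and the gap yield
\[
\|D(q)\|^2=(D(E_\ep a),D(q))\le o(\ep)(\|q\|+\|D(q)\|)\le o(\ep)\|D(q)\| .
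\]
With (H1) we get $\|q\|_{L^6}+\|D(q)\|=o(\ep)$. Therefore $J=\mathsf PE_\ep$ also satisfies (H4). In particular, $J$ is an isomorphism onto the range of $\mathsf P$, and $\lambda_1\ge C^{-1}\ep^2$.

\emph{Step 2: the invariant manifold.} Interpolation between $L^2$ and (H1) gives $\|u\|_{L^4}\le C\|u\|_{\cX}$. Thus $\langle\mathcal N(U),w\rangle=\int U\otimes U:D(w)$ defines a quadratic map $\mathcal N\colon\cX\to\cV'$ whose norm is bounded uniformly in $\ep$. For $u=\ep U$, equation \eqref{E:Weak} becomes
\begin{equation}\label{E:U}
U_t+AU=\ep\mathcal N(U)+\ep^2f_\ep .
\end{equation}
We multiply $\mathcal N(U)$ by a smooth compactly supported function of $\|U\|_{\cX}^2$ that equals one for $\|U\|_{\cX}\le R_1$. The number $R_1$ is large and independent of $\ep$. Lemma \ref{L:IM} applies to the truncated equation with $\theta=C\ep$, and gives $\|\Phi\|_{C^r}\le C\ep$.

Given $\mathbb B$, we take $R_1$ so large that the truncation is inactive in a unit neighborhood of the points $U=Ja+\Phi(Ja)$, $a\in\mathbb B$. In the time $\tau=\ep^2t$ the equation on the graph reads
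\[
(Ja_\tau,Ja')=-2\nu\ep^{-2}(D(Ja),D(Ja'))+\ep^{-1}\int U\otimes U:D(Ja')+(f_\ep,Ja')
\]
for all $a'\in\R^N$. Since $\|D(Ja')\|\le C\ep|a'|$, the terms containing $\Phi$ are $O(\ep)$ in $C^r(\mathbb B)$. So the equation is $a_\tau=G_\ep(a)$ with $G_\ep\to G_0$ in $C^r(\mathbb B)$. We have $G_0(a)\cdot a\le-La\cdot a+|b||a|$. Hence $G_\ep$ points inward on $\partial\mathbb B$ if $\mathbb B$ is large and $\ep$ is small. For $\iota_\ep(a)=\ep\{Ja+\Phi(Ja)\}$ we obtain (I1), and (I3) follows from the tracking estimate in Lemma \ref{L:IM}.

\emph{Step 3: weak solutions.} Let $\ep U$ be a Leray--Hopf solution. The energy inequality and $\lambda_1\ge C^{-1}\ep^2$ give
\[
\limsup_{t\to\infty}\|U(t)\|\le\ep^2\|f_\ep\|/\lambda_1\le C .
\]
Using the energy inequality again, we find $R_0$, independent of $\ep$ and of the solution, with the following property. Every sufficiently late interval of length one contains a time $t_0$ from which the energy inequality holds and at which $\|U(t_0)\|_{\cX}\le R_0$.

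By Duhamel's formula, the solution of the truncated equation starting from $U(t_0)$ has norm at most $R_0+C\ep$ in $\cX$ on $[t_0,t_0+2]$. Take $R_1>R_0+1$. For small $\ep$ this solution then solves \eqref{E:U}. It lies in Serrin's class $L^\infty_tL^4_x$, so it coincides with $U$ by weak-strong uniqueness \cite[Chapter V]{So}; with \eqref{E:Korn} the usual proof applies to \eqref{E:Weak}. Thus $U$ eventually solves the truncated equation and stays in the ball of radius $R_0+1$ in $\cX$. By Lemma \ref{L:IM} it converges exponentially to a solution on the graph. That solution eventually lies over $\mathbb B$ if $\mathbb B$ is large compared with $R_0$. This proves (I2).
\end{proof}

\section{Slow modes of nearly round regions}\label{S:Round}

\subsection{The limit strain}
Let $h\in C^\infty(S^2)$, and put $\varphi_a=K_a\cdot\nabla_Sh$ for $a\in\R^3$. This function has mean zero. We define a tensor field $S_a$, linear in $a$, on $O=B$ and on $O=S^2$.
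\begin{itemize}
\item On $B$, put $S_a=D(w_a)$, where $w_a$ minimizes $\|D(w)\|$ among the solenoidal $H^1$ fields with $w\cdot y=\varphi_a$ on $S^2$. A minimizer exists by Korn's inequality, and its strain is unique.
\item On $S^2$, put $S_a=\nabla_S^2\chi_a+\varphi_aP$, where $\Delta_S\chi_a=-2\varphi_a$ and $\nabla_S^2$ is the covariant Hessian.
\end{itemize}
We have $\int_O|K_a|^2=m|a|^2$, with $m=8\pi/15$ for $B$ and $m=8\pi/3$ for $S^2$. Define symmetric matrices $L_h$ and $M_h$ by
\[
m\,L_ha\cdot a=2\nu\|S_a\|_{L^2(O)}^2,\qquad m\,M_h=k_O\int_{S^2}h\,y\otimes y,\qquad k_B=1,\quad k_{S^2}=4 .
\]
Let $h_l$ be the component of $h$ in the spherical harmonics of degree $l$.

\begin{lemma}\label{L:Strain}
For $O=B$ and $O=S^2$ the following holds.
\begin{itemize}
\item[(a)] $\int_OS_a:D(v)=0$ for all $v\in\cV(O)$.
\item[(b)] $\|S_a\|_{L^2(O)}^2=\sum_{l\ge2}c_l\|K_a\cdot\nabla_Sh_l\|_{L^2(S^2)}^2$ with constants $0<c_l\le Cl$.
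\item[(c)] $\int_OK_a\otimes K_a:S_{a'}=m\,(M_ha\times a)\cdot a'$.
\end{itemize}
\end{lemma}

\begin{proof}
The operator $K_a\cdot\nabla_S$ is skew-adjoint and preserves the degree of spherical harmonics. Since $|K_a|^2=|a|^2-(a\cdot y)^2$ on $S^2$,
\begin{equation}\label{E:Torque}
\int_{S^2}|K_a|^2\varphi_{a'}=\int_{S^2}h\,K_{a'}\cdot\nabla_S(a\cdot y)^2=2\int_{S^2}h\,(a\cdot y)\{(a\times a')\cdot y\}=\frac{2m}{k_O}(M_ha\times a)\cdot a' .
\end{equation}

Let $O=B$. Then (a) is the Euler--Lagrange equation. As a function of the normal trace $\varphi$, the minimum of $\|D(w)\|^2$ is a rotation invariant quadratic form. By Bogovski\u\i's theorem it is bounded by $C\|\varphi\|_{H^{1/2}}^2$. Schur's lemma shows that it equals $\sum_lc_l\|\varphi_l\|^2$, where $0\le c_l\le Cl$. The minimum vanishes exactly when $\varphi$ is the normal trace of a rigid motion, that is, when $\varphi$ has degree one. This gives (b). Since $(K_a\cdot\nabla)K_a=-\nabla|K_a|^2/2$, integration by parts gives
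\[
\int_BK_a\otimes K_a:D(w_{a'})=\frac12\int_B\nabla|K_a|^2\cdot w_{a'}=\frac12\int_{S^2}|K_a|^2\varphi_{a'} ,
\]
and (c) follows from \eqref{E:Torque}.

Let $O=S^2$. The covariant divergence of $S_a$ is the gradient of $\Delta_S\chi_a+\chi_a+\varphi_a$, which gives (a). The tensor $S_a$ is the trace-free Hessian of $\chi_a$. By Bochner's formula $\|S_a\|^2=\frac12\|\Delta_S\chi_a\|^2-\|\nabla_S\chi_a\|^2$, so (b) holds with $c_l=2-4/\{l(l+1)\}$. Finally,
\[
\int_{S^2}K_a\otimes K_a:\nabla_S^2\chi_{a'}=\frac12\int_{S^2}\nabla_S|K_a|^2\cdot\nabla_S\chi_{a'}=\int_{S^2}|K_a|^2\varphi_{a'} .
\]
Hence the left-hand side of (c) is twice \eqref{E:Torque}.
\end{proof}

Adding a multiple of the identity to $M$ does not change $Mp\times p$. From now on we identify matrices $M$ that differ in this way.

\begin{lemma}\label{L:Design}
Let $L$ be positive definite and $M$ symmetric. For all small $s>0$ there is a polynomial $h$ with $L_h=L$ and $M_h=sM$. Given at most three points of $S^2$, there is also a smooth $h$ that vanishes near these points and for which $L_h$ and $M_h$ are arbitrarily close to $L$ and $sM$.
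\end{lemma}

\begin{proof}
The matrix $M_h$ depends only on $h_2$. We obtain $M_h=sM$ by taking for $h_2$ a constant multiple of $s\,y\cdot M^\circ y$, where $M^\circ$ is the trace-free part of $M$. Then $L_{h_2}=O(s^2)$, so $L'=L-L_{h_2}$ is positive definite for small $s$. Let $e_1,e_2,e_3$ be an orthonormal eigenbasis of $L'$.

Consider $Y=\operatorname{Re}(y\cdot e_1+\mathrm i\,y\cdot e_2)^l$ with $l\ge3$. The quadratic form $a\mapsto\|K_a\cdot\nabla_SY\|^2$ is invariant under the rotation by $2\pi/l$ about $e_3$. Its value at $e_3$ is $l^2\|Y\|^2$, and its trace is $l(l+1)\|Y\|^2$. Hence $L_Y$ is a positive multiple of
\[
e_3\otimes e_3+\frac1{2l}(I-e_3\otimes e_3).
\]
Take such a harmonic for each of the three axes, with three distinct large degrees. The three matrices are diagonal and close to $e_j\otimes e_j$, so $L'$ is a combination of them with positive coefficients. By Lemma \ref{L:Strain}(b), contributions of distinct degrees add. This proves the first claim.

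Adding an affine function to $h$ changes neither $L_h$ nor $M_h$. Three distinct points of $S^2$ are not collinear, so we may assume that $h$ vanishes at the given points. Cutting $h$ off in discs of radius $t$ about them changes it by $O(t^2)$ in $L^2$ and by $O(1)$ in $H^2$, hence by $O(t^{1/2})$ in $H^{3/2}$. By Lemma \ref{L:Strain}(b), $L_h$ is continuous in this norm, and so is $M_h$.
\end{proof}

\subsection{The curved thin domain and the surface}

\begin{lemma}\label{L:Shell}
Let $L_h$ and $M_h$ be defined with $O=S^2$, and suppose that $L_h$ is positive definite. Then \textup{(R2)} and \textup{(R3)}, with $f_\ep=K_b$, satisfy Assumption \ref{A:Slow} with $N=3$, $L=L_h$, and $\mathcal B(a)=M_ha\times a$.
\end{lemma}

\begin{proof}
We begin with (R2). By \cite[Lemma 5.1]{Mi1}, $\|\nabla u\|^2\le4\|D(u)\|^2+C\|u\|^2$ for $u\in\cV_\ep$. The function $U(y,z)=u((1+\ep h+\ep z)y)$ on $S^2\times(0,1)$ therefore satisfies
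\[
\|U\|_{H^1}+\ep^{-1}\|\partial_zU\|_{L^2}\le C(\|u\|+\|D(u)\|).
\]
Sobolev's inequality gives (H1).

Suppose that the right-hand side is bounded along a sequence $u_\ep$. Then a subsequence of $U_\ep$ converges weakly in $H^1$ and strongly in $L^2$ to a field $v(y)$. The derivatives of $u_\ep$ in directions orthogonal to $y$ converge weakly to those of $v$. The boundary condition gives $|u_\ep\cdot y|\le C\ep|u_\ep|$ on the boundary, so $v$ is tangential. Testing $u_\ep$ against gradients of functions of $y$ shows that $v$ is solenoidal. Thus
\begin{equation}\label{E:WeakLim}
v\in\cV(S^2),\qquad PD(u_\ep)P\rightharpoonup D(v).
\end{equation}
If $\|D(u_\ep)\|\to0$, then $v$ is a Killing field of $S^2$, that is, a rotation. By contradiction, (H2) holds on the orthogonal complement of the fields $K_a$.

To construct $E_\ep a$, put
\[
\zeta=\frac{|x|-1}{\ep}-h(y),\qquad \psi=|x|^2\{a\cdot y+\ep\psi_1(y)\},
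\]
where $\psi_1$ is to be chosen. The function $\zeta$ equals $0$ and $1$ on the two boundary components. Hence $\ep\nabla\psi\times\nabla\zeta$ belongs to $\cV_\ep$. It equals $K_a+\ep w+\ep^2w'$, where $w$ and $w'$ are smooth near $S^2$ and independent of $\ep$, and
\[
w=|x|\nabla_S\psi_1\times y-\{2(a\cdot y)y+\nabla_S(a\cdot y)\}\times\nabla_Sh .
\]
The field $w$ is solenoidal, and its radial component $w\cdot y=\varphi_a(y)$ does not depend on $|x|$. So $y\cdot D(w)y=0$, and the tangential part of $w$ on $S^2$ has divergence $-2\varphi_a$. By the Hodge decomposition we can choose $\psi_1$, linearly in $a$, so that this tangential part is $\nabla_S\chi_a$. Then, on $S^2$,
\[
D(w)=S_a+y\otimes\beta+\beta\otimes y
\]
for a smooth tangential field $\beta$. Define
\[
E_\ep a=\ep\nabla\psi\times\nabla\zeta+\ep^3\curl\{\zeta(1-\zeta)\,\beta(y)\times y\}\in\cV_\ep .
\]
The leading part of the last term is $\ep^2(1-2\zeta)\beta$, and the strain of that term is $-\ep(y\otimes\beta+\beta\otimes y)+O(\ep^2)$. Thus, uniformly in $\Omega_\ep$,
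\begin{equation}\label{E:Trial}
E_\ep a=K_a+O(\ep),\qquad \ep^{-1}D(E_\ep a)=S_a(y)+O(\ep).
\end{equation}
Now (H4) follows from Lemma \ref{L:Strain}(c), and (H3) from \eqref{E:WeakLim} and Lemma \ref{L:Strain}(a).

For (R3), every $u\in\cV_\ep$ satisfies $\|\overline\nabla u\|^2=2\|D(u)\|^2+\int\mathcal K|u|^2$, where $\mathcal K$ is the Gaussian curvature. This gives (H1). After pulling back to $S^2$ we obtain \eqref{E:WeakLim} and (H2) as before. We take $E_\ep a=\nabla\psi\times\nabla\zeta/|\nabla\zeta|$, which is tangential and solenoidal on the surface $\{\zeta=0\}$. Since $\ep|\nabla\zeta|=1+O(\ep^2)$ in $C^1$, this field equals $K_a+\ep w+O(\ep^2)$ in $C^1$. Its surface strain is the tangential part of its strain in $\R^3$. Hence \eqref{E:Trial} holds again, and (H3) and (H4) follow.
\end{proof}

\section{Domains with many cavities}\label{S:Net}

\subsection{Flow past an aperture}
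Write $X=(X',X_3)\in\R^3$. For small $d>0$ let $\Sigma$ be a closed set with smooth boundary and connected complement that has the following properties:
\begin{itemize}
\item it lies in the closed $d$-neighborhood of $\{X_3=0,\ |X'|\ge1\}$;
\item it coincides with the slab $\{|X_3|\le d\}$ where $|X'|\ge1+d$;
\item it is invariant under all orthogonal maps that preserve the $X_3$-axis.
\end{itemize}
Then $\cO=\R^3\setminus\Sigma$ consists of two half-spaces joined through a hole.

For horizontal vectors $\xi_\pm$, let $\cW(\xi_+,\xi_-)$ be the set of solenoidal fields $W$ on $\cO$ that are tangent to $\partial\cO$ and satisfy $\nabla W\in L^2(\cO)$ and $W-\xi_\pm\in L^6(\{\pm X_3>d\})$. We give $\cW(0,0)$ the norm $\|\nabla W\|_{L^2}+\|W\|_{L^6}$.

\begin{lemma}\label{L:Hole}
If $d$ is small enough, then $\|D(W)\|_{L^2(\cO)}$ has a unique minimizer $W$ in $\cW(\xi_+,\xi_-)$. It is linear in $(\xi_+,\xi_-)$ and has the following properties.
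\begin{itemize}
\item[(a)] $\int_{\cO}D(W):D(Z)=0$ for all $Z\in\cW(0,0)$.
\item[(b)] If $W_0\in\cW(\xi_+,\xi_-)$ vanishes for $|X|\le3$, then $W-W_0$ is a limit of elements of $\cW(0,0)$ with bounded support.
\item[(c)] $\|D(W)\|^2=c_+|\xi_++\xi_-|^2+c_-|\xi_+-\xi_-|^2$ with constants $0\le c_+<c_-$.
\end{itemize}
\end{lemma}

The proof is in Appendix \ref{S:App}. We fix such a number $d$ and put $\vartheta=3(c_++c_-)/(c_--c_+)$.

\subsection{Networks of tops}
A \emph{configuration} is a finite set of points $z_i\in\R^3$ with mutual distances at least $2$. We write $i\sim j$ if $|z_i-z_j|=2$, and we require this graph to be connected and to have degree at most three. For $i\sim j$ put $e_{ij}=(z_j-z_i)/2$ and $\Pi_{ij}=I-e_{ij}\otimes e_{ij}$. An \emph{admissible network} is a system
\begin{equation}\label{E:Net}
p_i'=-L_ip_i+M_ip_i\times p_i+b_i-\kappa\sum_{j\sim i}\Pi_{ij}p_j,\qquad p_i\in\R^3,
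\end{equation}
in which $\kappa>0$, the matrices $L_i$ and $M_i$ are symmetric, and $L_i-\vartheta\kappa I$ is positive definite.

We now define the domains. Let $h_i\in C^\infty(S^2)$ vanish near the points $e_{ij}$, $j\sim i$. Let $\sigma>0$ and $\rho=\sigma\ep^2$. The $i$-th cavity is
\[
B_i^\ep=z_i+\{zy\mid y\in S^2,\ 0\le z<1-d\rho+\ep h_i(y)\}.
\]
For small $\ep$ the cavities are disjoint. For each edge $e=\{i,j\}$ let $x_e=(z_i+z_j)/2$, and use the coordinates $X=(x-x_e)/\rho$ with third axis $e_{ij}$. On bounded sets of $X$, the two cavities are $\{\pm X_3>d+s_\ep(X')\}$, where $s_\ep\to0$ with all derivatives. Fix a smooth odd function $\varsigma$ with $\varsigma(t)=1$ for $t\ge d$. The maps
\begin{equation}\label{E:Flat}
X\mapsto(X',X_3+s_\ep(X')\varsigma(X_3))
\end{equation}
tend to the identity smoothly on bounded sets. We join the two cavities by the image of $\cO\cap\{|X_3|\le d\}$ under \eqref{E:Flat}. Doing this for all edges gives a smooth bounded connected domain $\Omega_\ep$. On any bounded set of $X$ and for small $\ep$, it is the image of $\cO$ under \eqref{E:Flat}.

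\begin{lemma}\label{L:Cav}
Define $L_{h_i}$ and $M_{h_i}$ with $O=B$, and suppose that each $L_{h_i}$ is positive definite. Let $f$ be a bounded field on $\R^3$ with $\int_Bf(z_i+x)\cdot K_a(x)\,dx=m\,b_i\cdot a$ for all $i$ and $a$. Then $\Omega_\ep$ and $f_\ep=f$ satisfy Assumption \ref{A:Slow}. The limit equation is
\begin{equation}\label{E:LimNet}
a_i'=-L_{h_i}a_i+M_{h_i}a_i\times a_i+b_i-\frac{2\nu\sigma}{m}\sum_{j\sim i}\Pi_{ij}\{(c_-+c_+)a_i+(c_--c_+)a_j\}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: compactness.} Apply \eqref{E:Korn} with $q=2$ on each cavity. Then apply it with $q=6$ on the image of $\cO\cap\{|X|<4\}$ for each edge, taking $O'$ inside a cavity. Since the second constant is invariant under dilations, we get
\begin{equation}\label{E:UK}
\|u\|_{L^6}+\|\nabla u\|\le C(\|u\|+\|D(u)\|).
\end{equation}
This proves (H1).

Suppose that the right-hand side is bounded along a sequence $u_\ep\in\cV_\ep$. After passing to a subsequence, we have two kinds of limits.
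\begin{itemize}
\item The restriction to $B_i^\ep$, pulled back to $B$, converges weakly in $H^1$ and strongly in $L^2$ to some $v_i$. This limit is solenoidal, and it is tangent to $S^2$ away from finitely many points. Thus $v_i\in\cV(B)$.
\item The fields $\rho^{1/2}u_\ep(x_e+\rho X)$ are bounded in $L^6$, and their gradients are bounded in $L^2$. They converge locally weakly to some $Z_e\in\cW(0,0)$.
\end{itemize}
By \eqref{E:UK}, the $L^2$ norm of $u_\ep$ on the necks tends to zero. If $\|D(u_\ep)\|\to0$, then every $v_i$ is a rotation. Hence (H2) holds on the orthogonal complement of the fields that are rotations about $z_i$ on each $B_i^\ep$ and zero on the necks.

\emph{Step 2: trial fields in the cavities.} Let $a=(a_i)$, and use $z_i$ as the origin in the $i$-th cavity. Choose a cutoff $\chi$ with $\chi=0$ near $0$ and $\chi=1$ near $1$. The map $\Theta(x)=x+(\ep h_i(y)-d\rho)\chi(|x|)x$ sends $B$ onto $B_i^\ep$ and depends smoothly on $\ep$. For a smooth $v\in\cV(B)$ we have
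\begin{equation}\label{E:Bulk}
\Theta_*(K_{a_i}+\ep v)=K_{a_i}+\ep(w^0+v)+O(\ep^2)\quad\text{in }C^1 .
\end{equation}
Here $w^0$ is solenoidal and independent of $v$, and smooth fields are extended slightly beyond $\overline B$. Tangency to $\partial B_i^\ep$, at first order in $\ep$, says that $w^0\cdot y=K_{a_i}\cdot\nabla_Sh_i$ on $S^2$. Since smooth fields are dense in $\cV(B)$, we can choose $v$ so that $D(w^0+v)$ is arbitrarily close in $L^2(B)$ to the tensor $S_i=S_{a_i}$ associated with $h_i$.

The field \eqref{E:Bulk} is the curl of a potential that vanishes on $\partial B_i^\ep$ and is bounded in $C^3$. For each edge at $i$, we multiply this potential by a fixed smooth function of $X$ that is $0$ for $|X|\le3$ and $1$ for $|X|\ge4$. We then take the curl and extend it by zero to the necks. Doing this in every cavity gives an element of $\cV_\ep$.

\emph{Step 3: trial fields at the apertures.} At the edge $e=\{i,j\}$ put
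\[
\xi_-=a_i\times e_{ij},\qquad \xi_+=-a_j\times e_{ij}.
\]
In the variable $X$, the two potentials divided by $\rho$ converge in $C^2$ on bounded sets to affine fields. These vanish on the planes $X_3=\pm d$ and have curls $\xi_\pm$. Thus the field of Step 2 converges there in $C^1$ to a field $W_0\in\cW(\xi_+,\xi_-)$ that vanishes for $|X|\le3$ and is locally constant for $|X|\ge4$.

We add the Piola transform under \eqref{E:Flat} of an element $Z\in\cW(0,0)$ of bounded support, viewed as a function of $x$ with unchanged amplitude. The sum still belongs to $\cV_\ep$. By Lemma \ref{L:Hole}(b), we can choose $Z$ so that $D(W_0+Z)$ is arbitrarily close in $L^2(\cO)$ to the strain $S_e$ of the minimizer.

We make these choices for a basis of vectors $a$, extend them linearly, and let the errors of approximation tend to zero sufficiently slowly as $\ep\to0$. Since $\ep^{-1}\rho^{-1}=\sigma^{1/2}\rho^{-3/2}$, we obtain linear maps $E_\ep$ such that, in $L^2(\Omega_\ep)$,
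\begin{align}
E_\ep a&=\sum_i1_{B_i^\ep}K_{a_i}(x-z_i)+o(1),\label{E:E1}\\
\ep^{-1}D(E_\ep a)&=\sum_iS_i(x-z_i)+\sigma^{1/2}\sum_e\rho^{-3/2}S_e\Bigl(\frac{x-x_e}{\rho}\Bigr)+o(1).\label{E:E2}
\end{align}
The tensors $S_i$ and $S_e$ are extended by zero. By \eqref{E:UK}, the convergence \eqref{E:E1} also holds in $L^4$.

\emph{Step 4: the limits.} For a sequence as in Step 1, the product of \eqref{E:E2} with $D(u_\ep)$ tends to
\[
\sum_i\int_BS_i:D(v_i)+\sigma^{1/2}\sum_e\int_{\cO}S_e:D(Z_e).
\]
This is zero by Lemmas \ref{L:Strain}(a) and \ref{L:Hole}(a), which proves (H3).

The aperture terms in \eqref{E:E2} concentrate at distinct points and tend weakly to zero. So they do not contribute to the cubic limit in (H4), which is given by Lemma \ref{L:Strain}(c). For the same reason, Lemma \ref{L:Hole}(c) shows that the squared norm of \eqref{E:E2} tends to
\[
\sum_i\|S_i\|^2+\sigma\sum_{e=\{i,j\}}\bigl\{c_+|\Pi_{ij}(a_i-a_j)|^2+c_-|\Pi_{ij}(a_i+a_j)|^2\bigr\}.
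\]
This form is positive definite, and it yields the linear terms of \eqref{E:LimNet}. The other two limits in (H4) follow from \eqref{E:E1}.
\end{proof}

\begin{proposition}\label{P:Net}
Given an admissible network, there are networks $G_0$ with the same configuration and with coefficients arbitrarily close to the given ones that have the following property. For the domains $\Omega_\ep$ associated with suitable $h_i$ and $\sigma$, and for a fixed $f\in C_c^\infty(\bigcup_i(z_i+B))^3$, the problem \eqref{E:NS} with the force $\ep^3f$ reduces to $G_0$.
\end{proposition}

\begin{proof}
Choose $\sigma$ so that $2\nu\sigma(c_--c_+)/m=\kappa$. The matrices
\[
L_i'=L_i-\frac{\vartheta\kappa}3\sum_{j\sim i}\Pi_{ij}
\]
are positive definite, because the degree is at most three. By Lemma \ref{L:Design}, for one small $s>0$ common to all $i$, there are functions $h_i$ vanishing near the points $e_{ij}$ with $L_{h_i}$ and $s^{-1}M_{h_i}$ arbitrarily close to $L_i'$ and $M_i$. On $z_i+B$ let $f$ be $s^{-1}b_i\times(x-z_i)$ times a suitably normalized radial cutoff. In the variables $p_i=sa_i$, the system \eqref{E:LimNet} is then arbitrarily close to \eqref{E:Net}. Lemma \ref{L:Cav} and Proposition \ref{P:Red} complete the proof.
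\end{proof}

\section{Universality of networks of tops}\label{S:ODE}

\begin{proposition}\label{P:ODE}
Let $F$ be a smooth vector field on a closed manifold $\cM$, and let $k\ge2$. There is an admissible network with a $k$-attracting invariant manifold diffeomorphic to $\cM$, on which the vector field is a positive constant multiple of a field arbitrarily close to $F$ in $C^{k-1}$.
\end{proposition}

We need the following placement lemma, which is proved in Appendix \ref{S:App}.

\begin{lemma}\label{L:Place}
Consider a finite connected directed graph in which each vertex has at least one incoming arrow, at least one outgoing arrow, and at most three arrows in all. It has a subdivision, with at least one new vertex on every arrow, whose underlying graph is that of a configuration $(z_i)$. Moreover, there are unit vectors $n_i$ such that every arrow $j\to i$ satisfies
\begin{equation}\label{E:Axes}
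z_i-z_j=\pm2n_j,\qquad n_i\ne\pm n_j .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{P:ODE}]
\emph{Step 1: a polynomial system.} Embed $\cM$ in some $\R^n$, and let $\pi$ be the nearest point projection onto $\cM$. For large $\Lambda$, the manifold $\cM$ is $k$-attracting for the field $F(\pi(x))-\Lambda(x-\pi(x))$. Approximate this field in $C^k$ near $\cM$ by a polynomial field $\mathcal P$. By Lemma \ref{L:NH}, $\mathcal P$ has a $k$-attracting manifold with induced field close to $F$. We fix a closed ball in $\R^n$ that contains this manifold in its interior.

\emph{Step 2: a circuit.} The map $x\mapsto x+\mathcal P(x)$ is computed by a finite acyclic circuit with two kinds of gates.
\begin{itemize}
\item A \emph{copy gate} has one input and sends it to two outputs.
\item An \emph{arithmetic gate} has one or two inputs and one output. It forms the sum $s$ of its inputs and a constant, and returns $\mu s$ or $\mu s^2$ for a fixed $\mu\in\R$.
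\end{itemize}
Products are obtained from $4st=(s+t)^2-(s-t)^2$. Since $\mu=0$ is allowed, we may assume that the circuit is connected. For each coordinate of $x$ we add a \emph{state vertex}, which receives the corresponding output of the circuit and supplies the corresponding input. We apply Lemma \ref{L:Place} to the resulting graph. The new vertices, called \emph{relays}, are arithmetic gates that return their input. Every directed cycle passes through a state vertex.

\emph{Step 3: one-way coupling.} Let $\alpha_i>0$, $\beta_i\in\R$, and $w_i^0\perp n_i$ be parameters. In \eqref{E:Net} we take
\[
L_i=\alpha_i\,n_i\otimes n_i+(I-n_i\otimes n_i),\qquad M_i=\kappa^{-1}n_i\otimes n_i,\qquad b_i=\kappa\alpha_i\beta_in_i+w_i^0 .
\]
This network is admissible for small $\kappa$. Write $p_i=\kappa\xi_in_i+w_i$ with $\xi_i\in\R$ and $w_i\perp n_i$. By \eqref{E:Axes}, $\Pi_{ij}n_i=0$ if $i\to j$, and $\Pi_{ij}w_j=w_j$ if $j\to i$. Hence, up to linear terms with coefficients $O(\kappa)$, the network becomes
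\begin{equation}\label{E:Neuron}
\xi_i'=\alpha_i(\beta_i-\xi_i)-\sum_{j\to i}n_i\cdot w_j,\qquad w_i'=w_i^0-w_i+\xi_i\,n_i\times w_i .
\end{equation}
By Lemma \ref{L:NH}, it suffices to find the required manifold for \eqref{E:Neuron} and then to take $\kappa$ small.

\emph{Step 4: separation of time scales.} Put $\alpha_i=\omega$ at the state vertices and $\alpha_i=1$ at all other vertices. Each state vertex is fed by one relay, which feeds no other vertex. At these relays we replace $(w_j,w_j^0)$ by $(\omega w_j,\omega w_j^0)$, which does not change their equations. The equation for $\xi_i$ at a state vertex then reads
\begin{equation}\label{E:State}
\xi_i'=\omega(\beta_i-\xi_i-n_i\cdot w_j),\qquad j\to i,
\end{equation}
and the other equations do not contain $\omega$.

Regard the variables in \eqref{E:State} as slow and all others as fast. When the slow variables are frozen, the fast system is triangular in the order of the circuit. The diagonal blocks of its linearization have the eigenvalues $-1$ and $-1\pm\mathrm i\xi_i$. Its unique equilibrium is determined recursively by
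\begin{equation}\label{E:Equil}
w_j=\frac{w_j^0}{1-\mathrm i\xi_j},\qquad \xi_i=\beta_i-\sum_{j\to i}n_i\cdot w_j\quad\text{($i$ not a state vertex)}.
\end{equation}
Here the plane $n_j^\perp$ is identified with $\mathbb C$ so that $n_j\times{}$ is multiplication by $\mathrm i$.

\emph{Step 5: programming the gates.} Since $n_i\neq\pm n_j$, the signal that $i$ receives from $j$ is
\[
-n_i\cdot w_j=\operatorname{Re}\frac{m_{ij}w_j^0}{1-\mathrm i\xi_j}
\]
for a complex number $m_{ij}\ne0$. Let $\eta>0$ be small. We represent a value $s$ in the circuit by $\eta s$. If $j$ has one successor $i$, we can choose $w_j^0$ so that $m_{ij}w_j^0$ is $-\mathrm i\mu$ or $-\mu/\eta$. For $\xi_j=\eta s$ the signal is then, respectively,
\[
\eta\mu s+O(\eta^3)\qquad\text{or}\qquad-\mu/\eta+\eta\mu s^2+O(\eta^3).
\]
This realizes the arithmetic gates. At the state vertices we use the first choice with $\mu=1$.

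At a copy gate $j$, choose $w_j^0$ so that $\mu_i=\operatorname{Re}(\mathrm i\,m_{ij}w_j^0)\ne0$ for both successors $i$. Each successor is a relay and receives a constant plus $\eta\mu_is+O(\eta^2)$. We give it the gain $1/\mu_i$ instead of $1$. At every vertex, $\beta_i$ is chosen to cancel the constant parts of the incoming signals and to add $\eta$ times the constant prescribed by the circuit.

Write the vector of slow variables as $\eta x$. By induction along the circuit, substituting \eqref{E:Equil} into \eqref{E:State} gives
\begin{equation}\label{E:Reduced}
x'=\omega\{-x+(x+\mathcal P(x))+O(\eta)\}=\omega\{\mathcal P(x)+O(\eta)\}
\end{equation}
in $C^k$ on the ball fixed in Step 1. We fix $\eta$ so small that Lemma \ref{L:NH} applies to the field in braces.

By Lemma \ref{L:Slow}, for small $\omega$ the system \eqref{E:Neuron} has a locally invariant graph over this ball. The vector field on the graph, divided by $\omega$, is $C^k$-close to that of \eqref{E:Reduced}. By Lemma \ref{L:NH} it has a $k$-attracting manifold diffeomorphic to $\cM$, with induced field close to $\omega F$ after division by $\omega$. The contraction transverse to the graph has a rate independent of $\omega$, while all rates along the graph are $O(\omega)$. Therefore this manifold is also $k$-attracting for the full system \eqref{E:Neuron} when $\omega$ is small.
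\end{proof}

\section{Proofs of the main results}\label{S:Pf}

\begin{proof}[Proof of Theorem \ref{T:Univ}]
Put $k=r+1$. Proposition \ref{P:ODE} gives an admissible network with a $k$-attracting manifold whose induced field, divided by a positive constant, is within $\delta/2$ of $F$ in $C^r$. By Lemma \ref{L:NH}, every vector field sufficiently $C^k$-close to the network near this manifold has such a manifold, with $\delta$ in place of $\delta/2$.

Choose $G_0$ in this neighborhood by Proposition \ref{P:Net}, and take $\mathbb B$ so large that it contains the manifold in its interior. For small $\ep$, the field $G_\ep$ lies in the same neighborhood. Composing the embedding of $\cM$ with $\iota_\ep$ gives $\Psi$, and (b) follows from (I1). Property (c) follows from (I3) and the last statement of Lemma \ref{L:NH}. The force is $O(\ep^3)$ in $C^r$ and $\|\iota_\ep\|_{L^4}\le C\ep$, so (a) and the bound on the force hold for small $\ep$.

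Finally, Assumption \ref{A:Slow} is unaffected if we add to $f_\ep$ any fields of $L^2$ norm at most $\ep$. Hence, for small $\ep$, the conclusions hold for all forces within $\ep^4$ of the chosen one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Hyp}]
A hyperbolic attractor persists under $C^1$-small perturbations of the vector field, up to orbit equivalence \cite{FH}. Apply Theorem \ref{T:Univ} with small $\delta$. By (c), (I3), and the continuity of the asymptotic phase on a $k$-attracting manifold \cite{HPS}, the image of the attractor under $\Psi$ attracts a neighborhood in $\cX$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Top}]
Use Lemma \ref{L:Design}, with $O=B$ for (R1) and $O=S^2$ for (R2) and (R3), to find $s>0$ and a polynomial $h$ with $L_h=L$ and $M_h=sM$. Put $b_0=b/s$. Assumption \ref{A:Slow} holds for (R2) and (R3) by Lemma \ref{L:Shell}. It holds for (R1) by Lemma \ref{L:Cav} with one cavity and no edges, where we may take $\rho=0$. By Proposition \ref{P:Red} the family reduces to $a'=-La+sMa\times a+b/s$. In the variable $p=sa$ this is \eqref{E:Top}.
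\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Lorenz}]
In Theorem \ref{T:Top} take
\[
L=\begin{pmatrix}10&-1&0\\-1&1&0\\0&0&8/3\end{pmatrix},\qquad M=\begin{pmatrix}1&0&0\\0&0&0\\0&0&0\end{pmatrix},\qquad b=\begin{pmatrix}0\\0\\-744\end{pmatrix}.
\]
The matrix $L$ is positive definite, and \eqref{E:Top} reads
\[
p_1'=-10p_1+p_2,\qquad p_2'=p_1-p_2-p_1p_3,\qquad p_3'=-\tfrac83p_3+p_1p_2-744 .
\]
The substitution $p=(x_1,10x_2,10x_3-279)$ turns this into \eqref{E:Lorenz}.

By Tucker's theorem \cite{Tu} (see also \cite{AP}), \eqref{E:Lorenz} has a robust attractor: there is a bounded trapping region in which every $C^1$-close vector field has a transitive singular-hyperbolic attractor as its maximal invariant set. By \cite{APPV}, such an attractor of a $C^2$ flow has sensitive dependence on initial data and supports a unique physical measure, which has a positive Lyapunov exponent. We apply these results to $G_\ep$, with $r=2$ and with $\mathbb B$ containing the trapping region. By (I3), the image of the attractor under $\iota_\ep$ attracts a neighborhood in $\cX$.
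\end{proof}

\appendix
\section{Proofs of auxiliary lemmas}\label{S:App}

\begin{proof}[Proof of Lemma \ref{L:Hole}]
The set $\cW(\xi_+,\xi_-)$ is not empty. It contains the curl of $(X_3\mp d)\,\xi_\pm\times e_3$ multiplied by a cutoff that vanishes for $|X|\le3$ and equals one for $|X|\ge4$. Korn's inequality on the two half-spaces and on a bounded part of $\cO$ shows that $\|D(\cdot)\|$ is an equivalent norm on $\cW(0,0)$. This gives existence, uniqueness, linearity, and (a).

The rotation by $\pi$ about the $X_3$-axis maps the minimizer $W$ to the minimizer for $(-\xi_+,-\xi_-)$, which is $-W$. It also preserves the flux through the hole. So this flux is zero, and $Z=W-W_0$ has zero flux as well. Multiply $Z$ by a cutoff that passes from one to zero in $\{R<|X|<2R\}$. The divergence of the product has mean zero on each of the two half-annuli, so Bogovski\u\i's theorem removes it. The resulting field has bounded support and differs from $Z$, in the norm of $\cW(0,0)$, by at most
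\[
C\bigl(\|\nabla Z\|_{L^2(|X|>R)}+\|Z\|_{L^6(|X|>R)}\bigr)\to0 .
\]
This proves (b).

The symmetries of $\cO$ force the minimum to have the form in (c), with $c_\pm\ge0$. It remains to show that $c_+<c_-$ for small $d$.

Let $\xi_\pm=\pm\xi$. By Korn's inequality on half-spaces, $\|W\mp\xi\|_{L^6(\pm X_3>d)}\le C\|D(W)\|$. The ball $\{|X|<1/2\}$ lies in $\cO$, and on it $W$ is within $C\|D(W)\|$ of a rigid motion in $L^2$. This rigid motion is close to $\xi$ on the cap $\{X_3>1/4\}$ of the ball and close to $-\xi$ on the opposite cap. Since rigid motions form a finite-dimensional space, $|\xi|\le C\|D(W)\|$. All these constants are independent of $d<1/4$, so $c_-$ is bounded below.

Now let $\xi_+=\xi_-=\xi$, and let $\varrho$ be the distance to the circle $\{X_3=0,\ |X'|=1\}$. Fix a smooth function $\theta$ on the complement of $\{X_3=0,\ |X'|\ge1\}$ with $|\nabla^j\theta|\le C\varrho^{-j}$ for $j=0,1,2$, such that $\theta=\operatorname{sgn}X_3$ where $|X_3|\le|X'|-1$ and where $|X|\ge3$. Choose a logarithmic cutoff $\chi(\varrho)$ that is zero for $\varrho\le d^{1/2}$, is one for $\varrho\ge d^{1/4}$, and satisfies
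\[
\varrho|\chi'|+\varrho^2|\chi''|\le C/|\log d| .
\]
For small $d$, the function $g=\chi\,(X_3-d\theta)$ vanishes on $\partial\cO$, and $\nabla g=e_3$ for $|X|\ge3$. Hence $\nabla g\times(\xi\times e_3)$ belongs to $\cW(\xi,\xi)$. Since $|X_3|\le\varrho$,
\[
4c_+\le C\|\nabla^2g\|_{L^2(\cO)}^2\le\frac{C}{|\log d|^2}\int_{d^{1/2}}^{d^{1/4}}\frac{d\varrho}{\varrho}+Cd^2\int_{d^{1/2}}^{4}\frac{d\varrho}{\varrho^3}\le\frac C{|\log d|}+Cd .
\]
Thus $c_+\to0$ as $d\to0$, which proves (c).
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Place}]
Draw the graph in $\R^3$ with smooth embedded arcs that are disjoint except at their ends and straight near their ends. At every vertex, let the outgoing arcs lie along $\pm e_1$ and the incoming arcs along $\pm e_2$, on distinct half-lines. This is possible because there are at most two of each kind.

Dilate the drawing by a large factor $R$. Starting from the tail of each arc, inscribe a polygon with sides of length $2$. A bump of width comparable to $R$ and height $O(R^{1/2})$ in the middle of the arc changes its length continuously by any prescribed bounded amount. By the intermediate value theorem, we may therefore assume that the polygon ends exactly at the head. For large $R$ the polygons turn by small angles, and different polygons approach each other only at common ends, where they meet at right or straight angles. So vertices that are not joined by a side are more than $2$ apart.

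Each polygon has many sides nearly parallel to $e_1$ and many nearly parallel to $e_2$. A small rotation of one side can be compensated by small rotations of one side of each of these two kinds, so that the ends stay fixed. By finitely many such moves, which leave the first and last sides unchanged, we make every two consecutive sides nonparallel. Let $n_i$ be the direction of a side leaving the vertex $i$. At the original vertices $n_i=\pm e_1$, and the incoming sides are parallel to $e_2$. Hence \eqref{E:Axes} holds for every arrow.
\end{proof}

\end{document}
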